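\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[ ]{Nonlinear Anderson localized states\\ with infinitely many frequencies\\ at arbitrary disorder}
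\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Wang showed that, in one dimension and at arbitrary disorder, superpositions of finitely many well separated Anderson localized eigenfunctions survive a weak nonlinearity. We prove this, almost surely, for every finite set of eigenfunctions, and also for an infinite set of {\it positive density}. The latter gives exponentially localized almost periodic solutions. The solutions are linearly stable, and the results hold on $\Z^d$ whenever the eigenfunctions are semi-uniformly localized.
\end{abstract}

\maketitle

\section{Introduction and the main theorems}

Our subject is the nonlinear random Schr\"odinger equation on $\Z^d$, $d\geq1$:
\begin{equation}\label{nls}
i\frac{\partial u}{\partial t}=Hu+\delta|u|^{2p}u,\qquad H=-\Delta+V,\quad p\in\N,\quad\delta>0 .
\end{equation}
Here $(\Delta u)(x)$ is the sum of $u$ over the nearest neighbours of $x$. The values $v_x$ of the potential $V$ are independent, with a common bounded and compactly supported density $g$.

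Write $|x|$ for the $\ell^\infty$ norm, $\la x\ra=1+|x|$, and $(f,f')=\sum_xf(x)f'(x)$, without complex conjugation. The {\it localization center} $\ell_j$ of an eigenfunction $\phi_j$ is the lexicographically first point where $|\phi_j|$ is maximal. Put $\la j\ra=\la\ell_j\ra$. Throughout the paper we assume semi-uniform localization:

\smallskip
\noindent{\bf (L)} There are $q>0$ and $0<\gamma\leq1$ such that, almost surely, $H$ has an orthonormal basis of real eigenfunctions $\{\phi_j\}_{j\in\N}$, with eigenvalues $\mu_j$, and
$$|\phi_j(x)|\leq C_V\la j\ra^qe^{-\gamma|x-\ell_j|},\qquad C_V<\infty .$$

When $d=1$, (L) is a theorem for every $g$, that is, at arbitrary disorder. See \cite{ks,gz} and \cite[Theorem 3.1]{lw}. When $d\geq2$, it is a theorem at large disorder, namely for small $\|g\|_\infty$, see \cite{ai,djls,aw}.

Fix any $0<\rho\leq\gamma/16$. For $S\subset\N$ and square summable amplitudes $a_j>0$,
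\begin{equation}\label{u0}
u_0(t,x)=\sum_{j\in S}a_je^{-i\mu_jt}\phi_j(x)
\end{equation}
solves the linear equation. We ask whether \eqref{nls} has a solution of the same type nearby.

\begin{definition}
The solution $u_0$ {\it persists}, with error $\zeta$ and constant $K$, if there are rationally independent frequencies $\omega_j$, $j\in S$, with $|\omega_j-\mu_j|\leq K\delta$, and a map $U:\T^S\to\ell^2(\Z^d)$, continuous in the product topology, with the following properties. For every $\theta$, the function $u(t)=U(\theta+\omega t)$ solves \eqref{nls}, and:
\begin{itemize}
\item[(P1)] for all $x\in\Z^d$ and $k\in S$,
$$\Big|U(\theta)(x)-\sum_{j\in S}a_je^{-i\theta_j}\phi_j(x)\Big|\leq\zeta e^{-\rho|x|/2},\qquad
|(U(\theta),\phi_k)-a_ke^{-i\theta_k}|\leq\zeta a_k;$$
\item[(P2)] for all $j\in\N$, the Fourier coefficients of $(U(\cdot),\phi_j)$ satisfy
$$|\hat u(n,j)|\leq Ke^{-(|n|_1+|\ell_j|)/K};$$
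\item[(P3)] (linear stability) the solutions of the equation linearized along $u$ with finitely supported initial data are $O(1+t^2)$ in $\ell^2$.
\end{itemize}
\end{definition}

Fix $\kappa,\kappa'>0$ with $\kappa+\kappa'<1$. We prove two theorems.

\begin{theorem}\label{thmA}
For almost every $V$ and {\rm every} finite set $S\neq\emptyset$, there are $K$ and $\delta_0>0$ with the following property. For each $0<\delta\leq\delta_0$, there is a set $A_\delta\subset[1,2]^S$ of measure at least $1-\delta^\kappa$ such that, for $a\in A_\delta$, the solution \eqref{u0} persists with error $\delta^{\kappa'}$ and constant $K$.
\end{theorem}

\begin{theorem}\label{thmB}
There are $c_0>0$ and $R_0$ such that to almost every $V$ one can assign, measurably, a number $K$, a set $Z\subset\Z^d$ of density $c_0$, and distinct eigenfunctions $\phi_{\alpha(x)}$, $x\in Z$, with $|\ell_{\alpha(x)}-x|\leq R_0$, so that the following holds. For $\xi\in[1,2]^{\Z^d}$, let
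$$u_0(t)=\sum_{x\in Z}\xi_x\,e^{-\rho|x|}\,e^{-i\mu_{\alpha(x)}t}\phi_{\alpha(x)}.$$
\begin{enumerate}
\item The probability that $u_0$ persists, with error $\delta^{\kappa'}$ and constant $K$, tends to $1$ as $\delta\to0$, uniformly in $\xi$.
\item For every $\xi$, almost surely, the set of $\delta\in(0,\delta_1)$ for which it does not persist has measure $o(\delta_1^{1+\kappa})$ as $\delta_1\to0$.
\end{enumerate}
In particular, for almost every $V$ and every $\delta>0$, equation \eqref{nls} has exponentially localized solutions which are almost periodic and not quasi-periodic.
\end{theorem}

\subsection{About Theorems \ref{thmA} and \ref{thmB}}
The closest earlier result is that of Liu and Wang \cite[Theorem 1.1]{lw}. It concerns $d=1$, a set of potentials of probability $1-\epsilon$, and finitely many eigenfunctions whose centers lie in large boxes far from one another. The excluded amplitudes have measure at most $e^{-|\log\delta|^{1/2}}$, and the error is $O(\delta^{1/2})$.

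Theorem \ref{thmA} contains that result. It holds with probability $1$ and allows the eigenfunctions to overlap in any way. For instance, $S$ may consist of all the eigenfunctions centered in a given box. It also gives a power bound on the excluded measure, linear stability, and all dimensions in which (L) holds.

Theorem \ref{thmB} removes the finiteness of the number of frequencies. A positive fraction of all the eigenfunctions is excited, and the amplitudes decay at an exponential rate $\rho$ which may be as small as one wishes.

\begin{remark}
Periodic solutions of \eqref{nls} were found by Albanese, Fr\"ohlich and Spencer \cite{afs}, and quasi-periodic solutions at large disorder by Bourgain and Wang \cite{bw}. Recently, finite dimensional tori were constructed for a disordered Stark model \cite{hs} and, almost surely, for a continuum equation with white noise potential \cite{djy}. Infinite dimensional tori on lattices go back to \cite{fsw,p90}, see also \cite{cdzz}. In those models the linear part is diagonal, and its frequencies are free parameters. We know of no earlier construction of such tori for \eqref{nls}, at any disorder. Their existence was suggested in \cite{jka}.
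\end{remark}

\begin{remark}
The set $Z$ is produced by the proof and cannot be prescribed. We do not prove persistence when {\it all} the eigenfunctions are excited. For $d\geq2$ and small disorder, the theorems are conditional on (L).
\end{remark}

\subsection{Ideas of the proof}
From \cite{lw} we take the use of the eigenfunction basis and of Minami's estimate, and the idea of estimating a combination of eigenvalues by varying a single $v_x$. In the nonlinear part of \cite{lw} the potential is frozen, and the parameters are the amplitudes. These move the frequencies only by $O(\delta)$, and by far less when the amplitudes decay. We keep the potential as the parameter, as was done in \cite{bw} at large disorder. This requires two facts about the linear operator.

\subsection{The good potentials}
The first fact is that the eigenfunctions are Lipschitz functions of $V$, although the point spectrum is dense. This is true on the set of {\it good} potentials, which have given localization and level spacing constants, after it is cut into cells of polynomially decreasing widths. Matching localized eigenfunctions by means of level spacing is a device of Elgart and Klein \cite{ek}.

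\subsection{Anderson localization and transversality}
The gradient of $\mu_j$ with respect to $V$ is $\phi_j^2$. The second fact is that, almost surely, {\it the functions $\phi_j^2$ are linearly independent}. This replaces the separation of the centers. For earlier work on pairs of gradients and on combinations of eigenvalues, see \cite{kl,fks}.

To prove it, we suppose that a dependence holds for a set of values of $v_x$ of positive measure. We extend it to complex $v_x$, and continue it to $v_x=\infty$ along a Brownian path. In the limit the site $x$ decouples and carries off one of the eigenfunctions. This leaves a shorter dependence, and permits an induction.

\subsection{Organization of the paper}
The linear independence is proved in sect.~\ref{s2}. In sect.~\ref{s3} we study the good potentials and estimate the small divisors. A KAM iteration is set up in sect.~\ref{s4}, and carried out in sect.~\ref{s5}, where both theorems are deduced.

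A word on measurability. Where the spectrum is simple and pure point, the eigenfunctions can be enumerated in a Borel way. Persistence asserts the existence of a pair $(\omega,U)$ subject to Borel conditions, so it defines an analytic set. Such sets are universally measurable, and we apply Fubini's theorem to them without comment.

\section{Random Schr\"odinger operators with sites removed}\label{s2}

Let $G\subset\Z^d$ have finite complement, and let $H_G$ be the restriction of $H$ to $\ell^2(G)$. Denote by $\one_x$ the indicator function of $x$, and by $\C^+$ the upper half plane.

We use spectral averaging \cite{sw}: when the other values of $V$ are fixed, the spectral measure of $\one_x$, integrated over $v_x\in\R$, is Lebesgue measure. Thus, given a null set of energies, for almost every $v_x$ it contains no eigenvalue whose eigenfunction is non-zero at $x$.

\begin{lemma}\label{lempp}
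Almost surely, $H_G$ has simple pure point spectrum.
\end{lemma}

This follows from classical results, see appendix \ref{app}. The aim of this section is:

\begin{theorem}\label{thmind}
Almost surely, the squares of any finite number of eigenfunctions of $H_G$ with distinct eigenvalues are linearly independent.
\end{theorem}

\subsection{Preparations}
Fix $x\in G$, and fix the potential off $x$ so that $H'=H_{G\setminus\{x\}}$ has simple pure point spectrum. Let $(\lambda_n,\chi_n)_{n\geq1}$ be its real normalized eigenpairs, and $c_n=(H_G\one_x,\chi_n)$. Put $\lambda_0=\infty$, $\chi_0=\one_x$, and
$$\psi_z=\one_x-\sum_{n\geq1}\frac{c_n\chi_n}{\lambda_n-z},\qquad f(z)=z+\sum_{n\geq1}\frac{c_n^2}{\lambda_n-z}.$$
These are defined on $\C^+\cup\mathcal E$, where $\mathcal E$ is the set of real $E\notin\{\lambda_n\}$ with $\sum c_n^2(\lambda_n-E)^{-2}<\infty$. On this set
\begin{equation}\label{diff}
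f(z)-f(z')=(z-z')(\psi_z,\psi_{z'}).
\end{equation}
On $\C^+$, let $h_0=\im z$ and $h_n=c_n^2\im z/|\lambda_n-z|^2$. Then
\begin{equation}\label{hn}
h:=\im f=\sum_{n\geq0}h_n,\qquad \frac{h_n(z)}{h(z)}=\frac{|(\psi_z,\chi_n)|^2}{\|\psi_z\|^2}.
\end{equation}

Let $w_t$, $t\geq0$, be Brownian motion in $\C^+$ conditioned to go to infinity. It solves $dw=dB+i\,dt/\im w$, where $B$ is a planar Brownian motion. Its imaginary part is a three dimensional Bessel process, and tends to $\infty$.

\begin{lemma}\label{lempath}
Let $z_0\in\C^+$, $f'(z_0)\neq0$ and $w_0=f(z_0)$. Almost surely, there is a unique continuous path $z_t\in\C^+$ starting at $z_0$ with $f(z_t)=w_t$ and $f'(z_t)\neq0$ for all $t\geq0$. Moreover there is a random index $n\geq0$, with $n=0$ or $c_n\neq0$, such that
$$\psi_{z_t}/(\psi_{z_t},\chi_n)\to\chi_n\quad\text{in }\ell^2,\qquad t\to\infty .$$
The event $n=0$ has positive probability.
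\end{lemma}

\begin{proof}
Let $\tilde z$ be Doob's $h$-transform \cite{doob} of Brownian motion in $\C^+$, started at $z_0$. It solves $d\tilde z=dB+\nabla\log h(\tilde z)\,dt$ up to its lifetime. Until it leaves any compact set, its law is absolutely continuous with respect to Wiener measure. So it avoids the countably many zeros of $f'$.

Since $h=\sum h_n$, the law of $\tilde z$ is the mixture of the $h_n$-transforms with weights $h_n(z_0)/h(z_0)$. A M\"obius map sending $\lambda_n$ to $\infty$ turns $h_n$ into a multiple of $\im z$. Hence the $h_n$-transform converges to $\lambda_n$, and $h\geq h_n\to\infty$ along it. The points $\lambda_n$ are distinct. By the Markov property, $h_n(\tilde z_t)/h(\tilde z_t)$ is therefore the conditional probability, given the past, that the limit is $\lambda_n$. By martingale convergence, it tends to $1$ on that event. In view of \eqref{hn}, this is the asserted convergence, along $\tilde z$. The event $n=0$ has probability $h_0(z_0)/h(z_0)>0$.

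In complex notation $\nabla h=i\overline{f'}$. So It\^o's formula gives
$$df(\tilde z)=f'(\tilde z)\,dB+i|f'(\tilde z)|^2dt/\im f(\tilde z).$$
After the time change $\int|f'(\tilde z)|^2dt$, the path $f(\tilde z)$ is an initial segment of a process with the law of $w$. It is unbounded, so it is the whole path. The time changed $\tilde z$ is the required lift. The lift is unique, and so is determined by $w$, because $f$ is locally injective along it.
\end{proof}

\subsection{Independence of the squares}

\begin{proof}[\bf Proof of Theorem \ref{thmind}]
We use induction on the number $b$ of eigenfunctions, for all $G$ at once. The case $b=0$ is empty. Fix $x\in G$ and the potential off $x$, so that $H'$ has simple pure point spectrum and any $b-1$ of the functions $\chi_n^2$, $n\geq1$, are independent. It suffices to show that for almost every $v=v_x$, there is no dependent $b$-tuple with a member that is non-zero at $x$. Suppose that this fails.

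{\bf Step 1: reduction to compact sets.}
An eigenfunction of $H_G$ that vanishes at $x$ is a multiple of some $\chi_n$ with $c_n=0$. Consider one that does not, with eigenvalue $E\notin\{\lambda_n\}$. Expanding it in the basis $\chi_n$ shows that $E\in\mathcal E$, that it is a multiple of $\psi_E$, and that $f(E)=v$.

By Egorov's theorem, $\mathcal E$ is, up to a null set, a countable union of compact sets $J$ on which $\sum c_n^2(\lambda_n-E)^{-2}$ converges uniformly. By spectral averaging we may disregard this null set, and also $\{\lambda_n\}$. For $r>0$ let
$$J^r=\{E+\zeta:\ E\in J,\ |\zeta|\leq r,\ \im\zeta\geq|\zeta|/2\}.$$
For such points, $|\lambda_n-E-\zeta|\geq|\lambda_n-E|/2$. Hence $\psi_z$ and $f(z)$ are continuous on $J^r$.

Intersect the sets $J$ with short rational intervals, and take $r$ small and rational. There are countably many choices. So we obtain $1\leq m\leq b$, compact sets $J_1,\dots,J_m$ with disjoint $J_i^r$, numbers $k_i\geq1$ with
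\begin{equation}\label{ki}
|(\psi_z,\psi_{z'})-k_i|\leq k_i/10\qquad\text{for }z,z'\in J_i^r,
\end{equation}
and distinct indices $n_{m+1},\dots,n_b\geq 1$ with $c_{n_i}=0$, such that the following holds. For $v$ in a compact set $B_0$ of positive measure, there are $z_i\in J_i$ with $f(z_i)=v$ for which
\begin{equation}\label{dep}
\psi_{z_1}^2,\dots,\psi_{z_m}^2,\ \chi_{n_{m+1}}^2,\dots,\chi_{n_b}^2\quad\text{are linearly dependent.}
\end{equation}
We may assume that $B_0$ has diameter less than $r/3$.

{\bf Step 2: extension to complex $v$.}
The set
$$T=\{w:\ \operatorname{dist}(\re w,B_0)\leq\im w\leq r/3\}$$
is a closed Jordan region with rectifiable boundary. We claim that $T\subset f(J_i^r)$. Write $w\in T\setminus B_0$ as $w=f(E)+\zeta$, with $E\in J_i$ and $|\re\zeta|\leq\im\zeta\leq r/3$. The closed disc with center $E+\zeta/k_i$ and radius $|\zeta|/(5k_i)$ lies in $J_i^r\cap\C^+$. On its boundary, \eqref{diff} and \eqref{ki} give
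$$|f(z)-f(E)-k_i(z-E)|\leq\tfrac{6}{50}|\zeta|<\tfrac15|\zeta|=|k_i(z-E)-\zeta| .$$
The claim follows by Rouch\'e's theorem.

By \eqref{diff} and \eqref{ki}, $f$ is injective on the compact set $J_i^r$. Its inverse $z_i(w)$ is thus continuous on $T$, and holomorphic in the interior. The same is true of every $b\times b$ minor of the values of the functions in \eqref{dep}, taken at $z_i=z_i(w)$. These minors vanish on $B_0$, a boundary set of positive length. By the Riesz--Privalov uniqueness theorem \cite[Chap.~6]{pom}, they vanish identically. So \eqref{dep} holds for all $w\in T$.

{\bf Step 3: continuation to $v=\infty$.}
Start $w_t$ at an interior point $w_0$ of $T$. Since $f(z_i(w))=w$ near $w_0$, we have $f'(z_i(w_0))\neq0$. By Lemma \ref{lempath}, there is a path $w_t$ which has lifts $z_{i,t}$ from all the points $z_i(w_0)$, with limiting indices $n_1,\dots,n_m$, and for which $n_1=0$. The minors continue analytically along this path, so \eqref{dep} holds at $(z_{i,t})_{i\leq m}$ for all $t$.

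The lifts start at different points, and by local injectivity they never meet. So \eqref{diff} gives $(\psi_{z_{i,t}},\psi_{z_{i',t}})=0$ for $i\neq i'$. In the limit $(\chi_{n_i},\chi_{n_{i'}})=0$, and hence $n_1,\dots,n_m$ are distinct. They differ from $n_{m+1},\dots,n_b$, because $c_{n_i}\neq0$ for $2\leq i\leq m$.

Letting $t\to\infty$ in \eqref{dep}, after normalizing as in Lemma \ref{lempath}, we find that $\one_x,\chi_{n_2}^2,\dots,\chi_{n_b}^2$ are dependent. Only the first of these is non-zero at $x$. So the other $b-1$ are dependent, which is a contradiction.
\end{proof}

\section{Random Schr\"odinger operators with good potentials}\label{s3}

Let $\tau=2d+2$. For $M\in\N$, denote by $\cV_M$ the set of potentials, with values in the support of $g$, for which $H$ has a real orthonormal eigenbasis satisfying
\begin{align}
|\phi_j(x)|&\leq M\la j\ra^qe^{-\gamma|x-\ell_j|},\label{loc}\\
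|\mu_i-\mu_j|&\geq M^{-1}\max(\la i\ra,\la j\ra)^{-\tau},\qquad i\neq j.\label{gap}
\end{align}
From now on, $C$ and $c$ are positive constants depending only on $M,d,p,g,q,\gamma,\rho$.

By \eqref{loc},
\begin{equation}\label{far}
|\phi_j(x)|\leq Ce^{-\gamma\max(|x|,|\ell_j|)/4}\qquad\text{unless }|\ell_j|/2\leq|x|\leq2|\ell_j|.
\end{equation}
So at least half of the mass of $\phi_j$ lies in $|x|\leq C\la j\ra$. Since $\sum_j\phi_j(x)^2=1$, it follows that
\begin{equation}\label{count}
\#\{j:\la j\ra\leq N\}\leq CN^d,\qquad\phi_j(\ell_j)^2\geq c\la j\ra^{-d}.
\end{equation}

\begin{lemma}\label{lemgood}
Almost surely, $V\in\cV_M$ for all large $M$.
\end{lemma}

\begin{proof}
We argue as in \cite[sect.~3]{lw}. By Minami's estimate \cite{mi}, for a box $\Lambda$ and an interval $I$, the probability that $H_\Lambda$ has two eigenvalues in $I$ is $O(|\Lambda|^2|I|^2)$. Let $\Lambda=[-2N,2N]^d$. Covering the spectrum by intervals, we see that $H_\Lambda$ has two eigenvalues within $4N^{-\tau}$ of each other with probability $O(N^{-2})$. Almost surely, this happens for finitely many $N$ only.

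Suppose that $i\neq j$, $\la i\ra,\la j\ra\leq N$ and $|\mu_i-\mu_j|<N^{-\tau}$. If $N$ is large, then by (L) the restrictions of $\phi_i,\phi_j$ to $\Lambda$ span a plane on which $\|(H_\Lambda-\mu_i)f\|\leq2N^{-\tau}\|f\|$. So $H_\Lambda$ has two such eigenvalues. Hence $N$ is bounded in terms of $V$, which gives \eqref{gap}.
\end{proof}

\subsection{Dependence on the potential}
Let $q_1=4q+\tau+2d+1$ and $0<\varepsilon<1$. At each site $x$, divide $\R$ into consecutive half open intervals of length $\varepsilon\la x\ra^{-q_1}$. A {\it cell} is a product $Q=\prod_xI_x$ of such intervals.

\begin{lemma}\label{lemmatch}
Let $\varepsilon$ be small, depending on $M$, and let $V,V'\in\cV_M$ lie in the same cell. Put $W=V'-V$. The eigenfunctions for $V'$ can be renumbered, and their signs chosen, so that for all $j$ we have $(\phi_j,\phi_j')\geq\sqrt{0.9}$ and
\begin{gather}
|\ell_j-\ell_j'|\leq C\log(2\la j\ra),\qquad|\mu_j-\mu_j'|\leq2\|W\|_\infty,\label{m1}\\
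|\phi_j(x)-\phi_j'(x)|\leq C\min\big(\|W\|_\infty\la j\ra^{q_1},\ \varepsilon\la j\ra^{-d-1}\big)e^{-\gamma|x-\ell_j|/4}.\label{m2}
\end{gather}
Here $\la j\ra=\la\ell_j\ra$, and $C$ does not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
Fix $j$, and let $b_i=(\phi_j,\phi_i')$ and $D_i=|\ell_j-\ell_i'|$. Put
$$w=\sup_x|W(x)|e^{-\gamma|x-\ell_j|/8}\leq\min(\|W\|_\infty,\ C\varepsilon\la j\ra^{-q_1}).$$
From \eqref{loc} and $\la\ell_i'\ra\leq\la j\ra(1+D_i)$,
\begin{equation}\label{over}
\|W\phi_j\|\leq Cw\la j\ra^q,\qquad\sum_x|\phi_j(x)\phi_i'(x)|e^{\gamma|x-\ell_j|/8}\leq C\la j\ra^{2q}e^{-\gamma D_i/2}.
\end{equation}
By \eqref{count}, the indices with $D_i>C\log(2\la j\ra)$ contribute at most $1/20$ to $\sum b_i^2=1$. By \eqref{gap}, the other $\mu_i'$ are $2c\la j\ra^{-\tau}$-separated. So all but at most one of them are at distance at least $c\la j\ra^{-\tau}$ from $\mu_j$. Since
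$$\sum_i(\mu_i'-\mu_j)^2b_i^2=\|W\phi_j\|^2\leq C\varepsilon^2\la j\ra^{-2\tau},$$
these contribute at most $1/20$ as well. Hence $b_i^2\geq0.9$ for exactly one $i$, and $D_i\leq C\log(2\la j\ra)$ for this $i$. By symmetry, $j\mapsto i$ is a bijection. We renumber so that $i=j$ and $b_j>0$. The identity
\begin{equation}\label{fh}
(\mu_j'-\mu_j)(\phi_j,\phi_j')=(W\phi_j,\phi_j')
\end{equation}
gives $|\mu_j'-\mu_j|\leq2\|W\phi_j\|$, and \eqref{m1} is proved.

For $i\neq j$, we have $(\mu_i'-\mu_j')b_i=((W+\mu_j-\mu_j')\phi_j,\phi_i')$. So \eqref{gap} and \eqref{over} give $|b_i|\leq Cw\la j\ra^{3q+\tau}e^{-\gamma D_i/3}$. Finally,
$$b_j(\phi_j'-\phi_j)=(1-b_j)\phi_j-\sum_{i\neq j}b_i\phi_i',\qquad0\leq1-b_j\leq\sum_{i\neq j}|b_i|.$$
Summing with \eqref{loc} and \eqref{count}, we get $|\phi_j'(x)-\phi_j(x)|\leq Cw\la j\ra^{4q+\tau+d}e^{-\gamma|x-\ell_j|/4}$. This implies \eqref{m2}.
\end{proof}

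The matching is transitive. Indeed, two unit vectors having inner product at least $\sqrt{0.9}$ with a third have inner product at least $0.8$, while unmatched eigenfunctions have inner product at most $\sqrt{0.1}$ in modulus.

So fix a {\it base potential} $V^0\in\cO:=Q\cap\cV_M$, with eigenfunctions $\phi_j^0$. Then $\mu_j$ and $\phi_j$ become functions of $V\in\cO$. {\it Whenever a base potential has been chosen, $\ell_j$ and $\la j\ra$ refer to $V^0$.} Let $\Lip$ denote the Lipschitz constant with respect to $\|V-V'\|_\infty$. By Lemma \ref{lemmatch}, \eqref{gap} holds on $\cO$ with $c$ in place of $M^{-1}$, and
\begin{equation}\label{lip}
\Lip\mu_j\leq2,\qquad\sup_\cO|\phi_j(x)|+\Lip\phi_j(x)\leq C\la j\ra^Ce^{-\gamma|x-\ell_j|/4}.
\end{equation}

\subsection{Transversal sets}
Given $S\subset\N$, let $\cN$ be the set of non-zero, finitely supported $n\in\Z^\N$ with $\sum_{j\notin S}|n_j|\leq2$. Call $S$ {\it $M$-transversal} for $V$ if
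\begin{equation}\label{trans}
\max_x\Big|\sum_jn_j\phi_j(x)^2\Big|\geq M^{-1}|n|_\infty\qquad\text{for all }n\in\cN\text{ with }n|_S\neq0 .
\end{equation}

\begin{lemma}\label{lemtrans}
There are $R$ and $c_0>0$ such that, almost surely:
\begin{enumerate}
\item every finite set $S\neq\emptyset$ is $M$-transversal for all large $M$;
\item there is a $4R$-transversal set $S(V)$, given by a Borel rule, whose centers are distinct and form a set of density $c_0$, and $|\phi_j(x)|\leq Re^{-\gamma|x-\ell_j|}$ for $j\in S(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be finite. Consider the real sequences $t$ with $\max_{j\in S}|t_j|=1$ which have at most two non-zero entries outside $S$, each of modulus at most $2$. We claim that for some $R'=R'(V,S)$, all of them satisfy
\begin{equation}\label{cpt}
\max_{|x|\leq R'}\Big|\sum_it_i\phi_i(x)^2\Big|\geq1/R'.
\end{equation}
If not, take counterexamples with $R'\to\infty$. Along a subsequence the coefficients converge, and each of the outside indices is either constant or tends to infinity. Since $\phi_i(x)\to0$ as $i\to\infty$, the limit is a non-trivial linear relation between squares. This contradicts Theorem \ref{thmind}. As $|n|_\infty\leq2\max_{j\in S}|n_j|$ in \eqref{trans}, (1) follows.

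Call $j$ {\it $R$-regular} if $|\phi_j(x)|\leq Re^{-\gamma|x-\ell_j|}$ for all $x$, and
$$\max_{|x-\ell_j|\leq R}\Big|\sum_it_i\phi_i(x)^2\Big|\geq1/R$$
for all $t$ as above with $S=\{j\}$. By \eqref{cpt}, each $j$ is $R$-regular for large $R$. The notion is translation covariant. So we can fix $R$ such that, with positive probability, $0$ is the center of an $R$-regular eigenfunction. Next fix $L$ with
$$\sum_{0\neq y\in L\Z^d}R^2e^{-2\gamma(|y|-R)}\leq\frac1{2R}.$$
By the ergodic theorem, the points of $L\Z^d$ which are centers of $R$-regular eigenfunctions have, almost surely, a non-random density $c_0>0$. At each of them select the $R$-regular eigenfunction with the lowest eigenvalue. This defines $S(V)$.

Let $n$ be as in \eqref{trans}, and let $j\in S(V)$ maximize $|n_j|$. At some $x$ with $|x-\ell_j|\leq R$, the index $j$ and the indices outside $S(V)$ together contribute at least $|n_j|/R$ in modulus. The rest of $S(V)$ contributes at most $|n_j|/(2R)$. This proves (2).
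\end{proof}

\subsection{Estimates on the small divisors}
Call a cell {\it heavy} if $\int_{I_x}g\geq\varepsilon\la x\ra^{-d-1}|I_x|$ for all $x$. Since $g$ has compact support, the cell of $V$ is heavy with probability $1-O(\varepsilon)$, where the implied constant depends only on $g$ and $d$. The conditional law $\PP_Q$ of $V$, given its cell $Q$, is a product measure. If $Q$ is heavy, then under $\PP_Q$
\begin{equation}\label{dens}
\text{the density of }v_x\text{ is at most }\|g\|_\infty\,\varepsilon^{-2}\la x\ra^{q_1+d+1}.
\end{equation}
Put $[n]=\sum_j|n_j|\la j\ra$.

\begin{lemma}\label{lemdiv}
There is $\varepsilon=\varepsilon_M\leq2^{-M}$ such that the following holds. Let $Q$ be heavy, and let $S$ be $M$-transversal for the base potential $V^0$. Let $\Omega_j$, $j\in\N$, be real functions on a Borel set $\cO'\subset\cO$, with
\begin{equation}\label{shift}
\sup_{\cO'}|\Omega_j-\mu_j|+\Lip(\Omega_j-\mu_j)\leq\varepsilon\la j\ra^{-\tau}.
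\end{equation}
Then for all $n\in\cN$ and $t>0$,
$$\PP_Q(V\in\cO':|n\cdot\Omega|<t)\leq C[n]^Ct .$$
\end{lemma}

\begin{proof}
Let $V,V'\in\cO'$ differ only at $x$. By \eqref{fh}, \eqref{m2} and \eqref{shift},
\begin{equation}\label{slope}
\Big|\frac{n\cdot\Omega(V')-n\cdot\Omega(V)}{v_x'-v_x}-\sum_jn_j\phi_j^0(x)^2\Big|\leq C\varepsilon\sum_j|n_j|\la j\ra^{-d-1},
\end{equation}
with $C$ independent of $\varepsilon$. Suppose that for some $x$, depending only on $n$ and $V^0$, with $|x|\leq C[n]$, the difference quotient is always at least $c[n]^{-d}$ in modulus. When the other values of $V$ are fixed, the event then confines $v_x$ to a set of diameter at most $C[n]^dt$. So \eqref{dens} gives the result.

{\bf Case 1: $n|_S\neq0$.} Take $x$ as in \eqref{trans}, for $V^0$. Then $\sum_{n_j\neq0}\phi_j^0(x)^2\geq1/M$, so $|x|\leq C[n]$ by \eqref{far}. By \eqref{count}, the right side of \eqref{slope} is at most $C\varepsilon|n|_\infty$. For small $\varepsilon$, the quotient is at least $1/(2M)$ in modulus.

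{\bf Case 2: $n|_S=0$.} Up to sign, $n$ is $e_i$, $e_i+e_j$ or $e_i-e_j$, where the $e_i$ are the basis vectors and $\la i\ra\leq\la j\ra$. Take $x=\ell_i$.

{\bf Case $2_1$:} $|\sum_kn_k\phi_k^0(x)^2|\geq\frac12\phi_i^0(x)^2$. This is at least $c\la i\ra^{-d}$ by \eqref{count}. The right side of \eqref{slope} is at most $C\varepsilon\la i\ra^{-d-1}$. So the quotient is large enough, for small $\varepsilon$.

{\bf Case $2_2$:} otherwise. Then $n=\pm(e_i-e_j)$ and $\phi_j^0(x)^2\geq c\la i\ra^{-d}$. By \eqref{far}, $\la j\ra\leq C\la i\ra$. For small $\varepsilon$, \eqref{gap} and \eqref{shift} give $|\Omega_i-\Omega_j|\geq c[n]^{-\tau}$ on all of $\cO'$. The event is empty for $t\leq c[n]^{-\tau}$, and the bound is trivial for larger $t$.
\end{proof}

We fix such an $\varepsilon_M$, small enough that also $C\varepsilon_M\leq1$ in \eqref{m2}, and speak of {\it $M$-cells}. By the Borel--Cantelli lemma and Lemma \ref{lemgood}, almost surely,
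\begin{equation}\label{heavy}
\text{for all large $M$, $V\in\cV_M$ and the $M$-cell of $V$ is heavy.}
\end{equation}

\section{The nonlinear analysis}\label{s4}

Both main theorems follow from a statement about a single cell.

\begin{theorem}\label{thmcell}
For every $M$ there is $K_M$ with the following property. Let $Q$ be a heavy $M$-cell, and let $V^0\in\cO=Q\cap\cV_M$. Let $S\neq\emptyset$, finite or infinite, be $M$-transversal for $V^0$, and let
\begin{equation}\label{amp}
M^{-1}\leq a_je^{\rho\la j\ra}\leq M,\qquad j\in S .
\end{equation}
If $K_M\delta\leq\eta\leq1$, then for all $V\in\cO$ outside a set of $\PP_Q$-measure at most $K_M\eta$, the solution \eqref{u0} persists with error $K_M\delta/\eta$ and constant $K_M$.
\end{theorem}

Changing the sign of $\phi_j$ amounts to shifting $\theta_j$ by $\pi$, so the choice of signs plays no role. The KAM step used below is of the type in \cite{p96}. Weights which record the positions of the modes go back to \cite{p90,bo}, and the weight $[k]$ is as in \cite{mp}. No KAM theorem is quoted.

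\subsection{The Hamiltonian}
Write $u=\sum u_j\phi_j$. Then \eqref{nls} reads $i\dot u_j=\partial\cH/\partial\bar u_j$, where
$$\cH=\sum_j\mu_j|u_j|^2+P_0,\qquad P_0=\frac\delta{p+1}\sum_x|u(x)|^{2p+2}.$$
Set $a_j=e^{-\rho\la j\ra}$ for $j\notin S$, and
$$u_j=a_j\sqrt{1+y_j}\,e^{-i\theta_j}\quad(j\in S),\qquad u_j=a_jz_j\quad(j\notin S).$$
The Poisson bracket becomes
$$\{G,F\}=\sum_{j\in S}a_j^{-2}(G_{\theta_j}F_{y_j}-G_{y_j}F_{\theta_j})-i\sum_{j\notin S}a_j^{-2}(G_{z_j}F_{\bar z_j}-G_{\bar z_j}F_{z_j}).$$
The vector field $X_F$ acts by $\ad_FG=\{G,F\}$. Up to a constant, $\cH=N(\mu)+P_0$, where
$$N(\Omega)=\sum_{j\in S}\Omega_ja_j^2y_j+\sum_{j\notin S}\Omega_ja_j^2z_j\bar z_j .$$
We treat $\theta,y,z,\bar z$ as independent vectors in complex $\ell^\infty$, and work on the domains
$$\cD(s)=\{\|\im\theta\|_\infty,\ \|y\|_\infty,\ \|z\|_\infty,\ \|\bar z\|_\infty<s/2\}.$$
As $\sum a_j^2<\infty$, the symplectic form is bounded and weakly non-degenerate there. All the Hamiltonians below are real on the real subspace, where $\theta,y$ are real and $\bar z$ is the conjugate of $z$.

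\subsection{Preparations}
Consider monomials $\m=e^{ik\cdot\theta}y^mz^l\bar z^{l'}$, with finitely supported multi-indices. Let $\deg\m=2|m|_1+|l|_1+|l'|_1$. Let $h(\m)$ be the largest $\la j\ra$ among the variables on which $\m$ depends, with $h(1)=0$. With $n(\m)=(k,l'-l)\in\Z^\N$,
\begin{equation}\label{hom}
\{\m,N(\Omega)\}=i(n(\m)\cdot\Omega)\,\m .
\end{equation}
For a function $f$ of $V$, put $|f|_*=\sup|f|+\eta\Lip f$, taken over the set of potentials under consideration. This norm is submultiplicative. For $G=\sum G_\m\m$, define
$$\|G\|_{s,r}=\sum_\m|G_\m|_*\,r^{\deg\m-2}\,e^{s([k]+h(\m))+2\rho h(\m)}.$$
Let $\|G\|'_{s,r}$ be the same sum with the extra factor $|k|_1+\deg\m$. Put
$$s_0=\rho/5,\qquad r_0=1/2,\qquad T_r(\theta,y,z,\bar z)=(\theta,4r^2y,2rz,2r\bar z).$$

\begin{lemma}\label{lemnorm}
Let $0<\sigma<s\leq s_0$ and $0<r\leq r_0$.
\begin{enumerate}
\item $\|P_0\|_{s_0,r_0}\leq C_0\delta$, where $C_0$ is a constant of the same kind as $C$.
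\item For $\nu\geq1$, $\|\ad_F^\nu G\|_{s-\sigma,re^{-\sigma}}\leq\nu!\,(C\sigma^{-1}\|F\|'_{s,r})^\nu\|G\|_{s,r}$.
\item If $s\geq3s_0/4$, then $T_r^{-1}X_G\circ T_r$ is holomorphic on $\cD(s_0)$. This field and its differential are bounded there by $C\|G\|_{s,r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coefficients of $u_j$ or $\bar u_j$, weighted by $r_0^{\deg\m}e^{s_0[k]}$, have absolute sum at most $2Me^{-(\rho-s_0)\la j\ra}$. Hence
$$\|P_0\|_{s_0,r_0}\leq C\delta\sum_x\sum_{j_1,\dots,j_{2p+2}}e^{(2\rho+s_0)\max_i\la j_i\ra}\prod_ie^{-(\rho-s_0)\la j_i\ra}|\phi_{j_i}(x)|_* .$$
Use $|\la j_i\ra-\la x\ra|\leq|x-\ell_{j_i}|$ and $2\rho+s_0-(2p+2)(\rho-s_0)\leq-\rho$. The right side is then at most
$$C\delta\sum_xe^{-\rho\la x\ra}\Big(\sum_je^{3\rho|x-\ell_j|}|\phi_j(x)|_*\Big)^{2p+2}.$$
Since $3\rho<\gamma/4$, the inner sum is at most $C\la x\ra^C$, by \eqref{lip} and \eqref{count}.

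(2) The bracket of two monomials $\m_1,\m_2$ is a sum over the indices $j$ that they share. Each term is $a_j^{-2}$ times a numerical factor times a monomial $\m$, with
$$\deg\m=\deg\m_1+\deg\m_2-2,\qquad[k]\leq[k_1]+[k_2],\qquad h(\m)\leq\max_ih(\m_i).$$
The moduli of the numerical factors add up to at most $\prod_{i}(|k_i|_1+\deg\m_i)$. Also $a_j^{-2}\leq M^2e^{2\rho\min_ih(\m_i)}$. Therefore $\|\{G,F\}\|_{s,r}\leq M^2\|G\|'_{s,r}\|F\|'_{s,r}$. Moreover, for $0<\sigma'\leq\sigma$,
$$\|G\|'_{s-\sigma',re^{-\sigma'}}\leq\frac C{\sigma'}\|G\|_{s,r},\qquad\|F\|'_{s-\sigma',re^{-\sigma'}}\leq e^2\|F\|'_{s,r}.$$
Apply these in $\nu$ steps of size $\sigma/\nu$, and use $\nu^\nu\leq e^\nu\nu!$.

(3) The field in question is $X_{\tilde G}$, where $\tilde G=(2r)^{-2}G\circ T_r$ and $\|\tilde G\|_{s,r_0}=\|G\|_{s,r}$. So we may take $r=r_0$. On $\cD(s_0)$, the moduli of all first and second partial derivatives of $\m$ add up to at most $Ce^{3s_0|k|_1/4}r_0^{\deg\m}$. For each variable of $\m$, we have $a_j^{-2}\leq M^2e^{2\rho h(\m)}$. So the series for $X_G$ and its differential converge uniformly, with the stated bound.
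\end{proof}

Let $\beta=(d+1)/(d+2)$. By \eqref{count}, the $m$-th smallest $\la j\ra$ is at least $cm^{1/d}$. So for $0<t\leq1$,
$$\#\{n:[n]\leq N\}\leq e^{tN}\prod_j\coth\frac{t\la j\ra}2\leq\exp(tN+Ct^{-d}).$$
Taking $t=N^{-1/(d+1)}$, the count is at most $\exp(CN^{d/(d+1)})$. As $\beta>d/(d+1)$, for every $C$ there is $C'$ with
\begin{equation}\label{sum}
\sum_{n\in\cN}[n]^Ce^{-[n]^\beta}\leq C'.
\end{equation}

\subsection{The induction hypothesis}
With a large constant $C_1$, to be chosen in terms of $M$, set $E_0=C_0\delta/\eta$ and
\begin{gather*}
\sigma_\nu=\frac{s_0}{16(\nu+1)^2},\qquad s_{\nu+1}=s_\nu-2\sigma_\nu,\qquad\Gamma_\nu=e^{C_1(\nu+1)^{2d+2}},\\
E_{\nu+1}=\Gamma_\nu E_\nu^{4/3},\qquad r_{\nu+1}=E_\nu^{1/3}r_\nu .
\end{gather*}
Then $s_\nu\geq3s_0/4$. By taking $K_M$ large, we make $E_0$ as small as needed. Since $\sum(3/4)^\nu\log\Gamma_\nu<\infty$,
\begin{equation}\label{conv}
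E_\nu\leq(CE_0)^{(4/3)^\nu},\qquad\sum_\nu\Gamma_\nu E_\nu\leq CE_0 .
\end{equation}

At step $\nu$ there is a Borel set $\cO_\nu$ and, for $V\in\cO_\nu$, there are real frequencies $\Omega^\nu$, a series $P_\nu$ and a map $\Psi_\nu$. We start from $\cO_0=\cO$, $\Omega^0=\mu$ and $\Psi_0=\mathrm{id}$. The hypothesis is the following, where Hiii and Hiv are void for $\nu=0$.

\begin{itemize}
\item[\bf Hi.] $\cH\circ\Psi_\nu=N(\Omega^\nu)+P_\nu+\mathrm{const}$ on $T_{r_\nu}\cD(s_\nu)$.
\item[\bf Hii.] $\|P_\nu\|_{s_\nu,r_\nu}\leq\eta E_\nu$.
\item[\bf Hiii.] $\Psi_\nu=\Psi_{\nu-1}\circ\Phi_\nu$, where $\Phi_\nu:\cD(s_\nu)\to\cD(s_{\nu-1})$ is holomorphic and symplectic, preserves the real subspace, and satisfies
$$\|\Phi_\nu-\mathrm{id}\|,\ \|D\Phi_\nu-I\|\leq\Gamma_{\nu-1}E_{\nu-1}.$$
\item[\bf Hiv.] $\cO_\nu\subset\cO_{\nu-1}$, $\PP_Q(\cO_{\nu-1}\setminus\cO_\nu)\leq C2^{-\nu}\eta$, and
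$$|\Omega_j^\nu-\Omega_j^{\nu-1}|_*\leq M^2\eta E_{\nu-1}e^{-s_0\la j\ra/2}.$$
\end{itemize}

\section{Proof of the Theorems}\label{s5}

\begin{proof}[\bf Proof of the induction hypothesis]
Step $0$ is Lemma \ref{lemnorm}(1). Assume the hypothesis up to step $\nu$, and drop the index $\nu$ from $s,r,\sigma,E,\Gamma,P,\Omega$. By Hiv and \eqref{conv}, $\Omega$ satisfies \eqref{shift} if $E_0$ is small. Let
\begin{equation}\label{dio}
\cO_{\nu+1}=\{V\in\cO_\nu:\ |n\cdot\Omega|\geq\eta2^{-\nu}e^{-[n]^\beta}\text{ for all }n\in\cN\}.
\end{equation}
Lemma \ref{lemdiv} and \eqref{sum} give the measure estimate in Hiv. As $\Lip\Omega_j\leq3$, on $\cO_{\nu+1}$ we have
$$|(n\cdot\Omega)^{-1}|_*\leq4^{\nu+1}\eta^{-1}[n]e^{2[n]^\beta}.$$

The monomials of degree at most $2$ with $n(\m)=0$ are $1$, $y_j$ and $z_j\bar z_j$. So we can write
$$P=\mathrm{const}+N(\hat\Omega)+P^{\rm low}+P^{\rm high},$$
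where $P^{\rm high}$ contains the monomials of degree at least $3$, and those in $P^{\rm low}$ have degree at most $2$ and $n(\m)\in\cN$. Put $\Omega^{\nu+1}=\Omega+\hat\Omega$. The coefficient of $y_j$ or $z_j\bar z_j$ in $P$ is $a_j^2\hat\Omega_j$. So Hii gives the rest of Hiv.

Let $F=\sum_\m P^{\rm low}_\m\,\m/(i\,n(\m)\cdot\Omega)$. By \eqref{hom}, $\ad_FN(\Omega)=-P^{\rm low}$. For the monomials of $F$, we have $[n(\m)]\leq2([k]+h(\m))$. Hence
$$\|F\|'_{s-\sigma,r}\leq C4^\nu E\sup_{t\geq1}t^2e^{4t^\beta-\sigma t}\leq4^\nu e^{C\sigma^{-d-1}}E .$$
We choose $C_1$ so large that $C\sigma^{-1}\|F\|'_{s-\sigma,r}\leq\Gamma E/2$ for each of the constants $C$ in the rest of this proof. By \eqref{conv}, $\Gamma E$ is small.

Since $F$ has degree at most $2$, $\|F\|_{s-\sigma,r_0}\leq\|F\|_{s-\sigma,r}\leq\|F\|'_{s-\sigma,r}$. So Lemma \ref{lemnorm}(3) applies with both $r_0$ and $r$. It shows that the flow of $X_F$, for complex times $|t|\leq2$, maps $\cD(s_{\nu+1})$ into $\cD(s)$, and $T_r\cD(s_{\nu+1})$ into $T_r\cD(s)$. Let $\Phi_{\nu+1}$ be the time one map. Then Hiii follows from the same bound and Gronwall's inequality.

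Taylor's formula in $t$ gives Hi at step $\nu+1$, with
$$P_{\nu+1}=P^{\rm high}+\sum_{m\geq1}\ad_F^m\Big(\frac P{m!}-\frac{P^{\rm low}}{(m+1)!}\Big).$$
By Lemma \ref{lemnorm}(2), the series has norm at most $\frac12\Gamma E\cdot\eta E$ at $(s-2\sigma,re^{-\sigma})$. Passing to the radius $r_{\nu+1}=E^{1/3}r$ multiplies this norm by at most $E^{-2/3}$. Passing from $r$ to $r_{\nu+1}$ multiplies the norm of $P^{\rm high}$ by at most $E^{1/3}$. Thus
$$\|P_{\nu+1}\|_{s_{\nu+1},r_{\nu+1}}\leq\eta(1+\Gamma/2)E^{4/3}\leq\eta E_{\nu+1},$$
which is Hii.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmcell}]
By Hiv, $\PP_Q(\cO\setminus\bigcap_\nu\cO_\nu)\leq C\eta$. Fix $V\in\bigcap_\nu\cO_\nu$. Then $\Omega^\nu$ converges to some $\Omega$, with $|\Omega_j-\mu_j|\leq C\eta E_0\leq C\delta$. Put $\omega=\Omega|_S$. By \eqref{conv}, the convergence is faster than $2^{-\nu}$. So \eqref{dio}, for large $\nu$, shows that the $\omega_j$ are rationally independent.

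By Hiii and \eqref{conv}, $\Psi_\nu$ converges uniformly on $\cD(3s_0/4)$ to a map $\Psi$, with
\begin{equation}\label{close}
\|\Psi-\mathrm{id}\|,\ \|D\Psi-I\|\leq CE_0,
\end{equation}
and the same bounds hold for each $\Psi_\nu$. By Cauchy's estimates, the fields $Y_\nu=(D\Psi_\nu)^{-1}X_\cH\circ\Psi_\nu$ converge on $\cD(s_0/2)$, together with their differentials, to $Y=(D\Psi)^{-1}X_\cH\circ\Psi$.

Near the real torus $y=z=\bar z=0$, Hi gives $Y_\nu=X_{N(\Omega^\nu)}+X_{P_\nu}$. On this torus, by Hii and Lemma \ref{lemnorm}(3),
\begin{equation}\label{jet}
T_{r_\nu}^{-1}X_{P_\nu}\to0,\qquad T_{r_\nu}^{-1}(DX_{P_\nu})T_{r_\nu}\to0 .
\end{equation}
Hence $Y=(\omega,0,0,0)$ there. Let $U(\theta)=\sum_ju_j\phi_j$, with $u_j$ evaluated at $\Psi(\theta,0,0,0)$. Then $U(\theta+\omega t)$ solves \eqref{nls}.

Each $X_F$ is a uniform limit of vector fields which involve finitely many variables and are periodic in $\theta$. So each component of $\Psi-\mathrm{id}$ is periodic, and continuous in the product topology. Since $|u_j|\leq Ca_j$, the map $U$ is continuous on $\T^S$.

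By \eqref{close}, $u_j$ differs from its unperturbed value by at most $CE_0a_j$. Also $\sum_ja_j|\phi_j(x)|\leq Ce^{-\rho|x|/2}$, by \eqref{lip} and \eqref{count}. This gives (P1). The function $u_j$ is holomorphic and bounded by $Ca_j$ for $\|\im\theta\|_\infty<s_0/4$. This gives (P2), where we use \eqref{m1} to return to the centers for $V$.

For (P3), order the variables as $\theta$, $(z,\bar z)$, $y$. The second limit in \eqref{jet} implies that the diagonal and lower triangular blocks of $DX_{P_\nu}$ tend to $0$. So along the torus, the real variational equation of $Y$ has the form
$$\frac{d\hat y}{dt}=0,\qquad\frac{d\hat z}{dt}=-i\Omega\hat z+O(\|\hat y\|_\infty),\qquad\frac{d\hat\theta}{dt}=O(\|\hat y\|_\infty+\|\hat z\|_\infty).$$
As $\Omega$ is real and diagonal, the solutions are $O(1+t^2)$ in $\ell^\infty$. By \eqref{close}, this norm is equivalent to the norm $\sup_j|(f,\phi_j)|/a_j$ of the corresponding variation $f$ of $u$. The latter controls the $\ell^2$ norm, and is finite for finitely supported $f$ by \eqref{lip}.
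\end{proof}

In the two remaining proofs, fix $\kappa_1$ with $\kappa<\kappa_1<1-\kappa'$. We apply Theorem \ref{thmcell} with $\eta=\delta^{\kappa_1}$, so that the error is $o(\delta^{\kappa'})$.

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
Call an ordered set $S$ of $b$ eigenfunctions {\it $M$-admissible} for $V$ if $V\in\cV_M$, the $M$-cell of $V$ is heavy, $S$ is $M$-transversal for $V$, and $2e^{\rho\la j\ra}\leq M$ for $j\in S$. By \eqref{heavy} and Lemma \ref{lemtrans}(1), almost surely every finite $S$ is $M$-admissible for some $M$. So we may fix $b$ and $M$.

Within a cell, identify the eigenfunctions of different good potentials by Lemma \ref{lemmatch}. By \eqref{m1} and \eqref{count}, at most $C$ ordered sets are admissible for some potential in the cell. For each of them, apply Theorem \ref{thmcell} with such a potential as $V^0$. Condition \eqref{amp} holds for all $a\in[\frac12,2]^b$.

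Let $\delta_m=2^{-m}$. Let $B_m(V)$ be the set of $a\in[\frac12,2]^b$ for which the conclusion of Theorem \ref{thmcell} fails at $\delta=\delta_m$, for some $S$ admissible for $V$. Integrating over $a$ and over the cells gives $\mathbb E\,{\rm Leb}(B_m)=O(\delta_m^{\kappa_1})$. Hence $\sum_m\delta_m^{-\kappa}{\rm Leb}(B_m)$ has finite expectation. So ${\rm Leb}(B_m)=o(\delta_m^\kappa)$ almost surely.

Finally, let $\delta_{m+1}<\delta\leq\delta_m$, and $\lambda=(\delta/\delta_m)^{1/(2p)}\in(\frac12,1]$. A function $u$ solves \eqref{nls} with coupling $\delta$ if and only if $\lambda u$ solves it with coupling $\delta_m$. So for small $\delta$ we may take $A_\delta=[1,2]^b\setminus\lambda^{-1}B_m(V)$ and $K=2K_M$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
Consider the potentials satisfying Lemma \ref{lemtrans}(2). Let $X_M$ consist of those for which $M$ is the least integer, not smaller than $\max(4R,6)$, such that $V\in\cV_M$ and the $M$-cell of $V$ is heavy. By \eqref{heavy}, these Borel sets partition a set of full probability.

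By the Jankov--von Neumann selection theorem, we can choose measurably one base potential $V^0\in Q\cap X_M$ in each $M$-cell $Q$ that meets $X_M$. For $V\in Q\cap X_M$, let $K=K_M$, and let $Z$ be the set of centers of $S(V^0)$. For $x\in Z$, let $\phi_{\alpha(x)}$ be the eigenfunction for $V$ matched with the member of $S(V^0)$ centered at $x$. By \eqref{m2},
$$|\phi_{\alpha(x)}(y)|\leq(R+1)e^{-\gamma|y-x|/4}.$$
Since $\phi_{\alpha(x)}$ is normalized, its maximum is bounded below in terms of $R,\gamma,d$. So its center is within a fixed distance $R_0$ of $x$.

The amplitudes $\xi_xe^{-\rho|x|}$ satisfy \eqref{amp}. Let $\mathcal B_\delta$ be the event that $u_0$ does not persist with error $\delta^{\kappa'}$ and constant $K$. Integrating Theorem \ref{thmcell} over the cells, we obtain
$$\PP(\mathcal B_\delta\cap X_M)\leq K_M\delta^{\kappa_1}$$
for all $\xi$, once $\delta$ is small in terms of $M$. Since $\sum_M\PP(X_M)=1$, this proves (1). It also shows that $\int_0^1\one_{\mathcal B_\delta}\,\delta^{-1-\kappa}d\delta$ is integrable on each $X_M$. So this integral is finite almost surely, which proves (2).

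By (2), for almost every $V$ the solution with $\xi\equiv1$ persists for some $\delta<1$. The function $u(t)=U(\omega t)$ is almost periodic, and exponentially localized by (P1). Again by (P1), the mean value of $e^{i\omega_jt}(u(t),\phi_j)$ is non-zero for every excited $j$. So $u$ has infinitely many rationally independent Fourier exponents, and is not quasi-periodic. Multiplying $u$ by a constant gives such a solution for any other $\delta>0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lempp}}\label{app}

Let $\mathcal R_G(z)=(H_G-z)^{-1}$, and fix $V$ as in (L). We claim that for almost every $E$,
\begin{equation}\label{swc}
\sup_{\epsilon>0}\|\mathcal R_G(E+i\epsilon)\one_y\|<\infty\qquad\text{for all }y\in G.
\end{equation}
Let first $G=\Z^d$. The square root of the supremum is at most $\sum_j|\phi_j(y)|^{1/2}|\mu_j-E|^{-1/2}$. This is locally integrable in $E$, because $\sum_j|\phi_j(y)|^{1/2}<\infty$ by \eqref{far} and \eqref{count}, which use only (L). The claim passes from $G$ to $G\setminus\{x\}$ by the formula
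$$\mathcal R_{G\setminus\{x\}}(z)\one_y=\mathcal R_G(z)\one_y-\frac{(\one_x,\mathcal R_G(z)\one_y)}{(\one_x,\mathcal R_G(z)\one_x)}\mathcal R_G(z)\one_x .$$
Indeed, the denominator is a non-zero Herglotz function, so it has non-zero boundary values almost everywhere.

The Simon--Wolff theorem \cite{sw} states that if \eqref{swc} holds for almost every $E$, then the spectral measure of $\one_y$ is pure point for almost every value of $v_y$. So $H_G$ almost surely has pure point spectrum.

On a connected subgraph of $\Z^d$, with independent absolutely continuous $v_x$, the point spectrum is almost surely simple \cite{si,jl}. The operators on the different components of $G$ are independent, and by spectral averaging a given number is almost surely not an eigenvalue. So almost surely they have no common eigenvalue. \hfill$\square$

\end{document}
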